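# Spheres of constant anisotropic mean curvature in three-dimensional Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meeks, Mira, Pérez and Ros classified the constant mean curvature spheres in homogeneous Riemannian three-manifolds. We extend their existence and uniqueness theorem, with its sharp Cheeger threshold, from Riemannian area to every smooth, even, elliptic, left-invariant surface energy on every simply connected three-dimensional Lie group. The area estimate at the centre of the proof is obtained by a new and much shorter method. We also prove new cases of the embeddedness conjecture for Riemannian constant mean curvature spheres, including all spheres for an open set of metrics on $\widetilde{\mathrm{SL}}(2,\mathbb R)$.

## 1. Introduction

Let $G$ be a simply connected three-dimensional Lie group with Lie algebra $\mathfrak g$ and identity $1$. Then $G$ is solvable, $\widetilde{\mathrm{SL}}(2,\mathbb R)$, or $\mathrm{SU}(2)$. In the first two cases it is diffeomorphic to $\mathbb R^3$. See [MP] for background.

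Let $F$ be a norm on $\mathfrak g^*$ such that, away from $0$, $F^2$ is smooth with positive definite Hessian. Fix an auxiliary inner product on $\mathfrak g$. It identifies $\mathfrak g^*$ with $\mathfrak g$ and gives $G$ a left-invariant metric.

For a co-oriented immersed surface $f:\Sigma\to G$, the *Gauss map* $\nu:\Sigma\to S^2\subset\mathfrak g$ is the unit normal, left translated to $1$. Put
$$\mathcal A(f)=\int_\Sigma F(\nu)\,dA .$$
The *anisotropic mean curvature* $\Lambda$ is defined by requiring that a variation with normal speed $u$ change $\mathcal A$ at the rate $\int\Lambda u\,dA$. Reversing $\nu$ changes the sign of $\Lambda$. A *$\lambda$-sphere* is a co-oriented immersion of $S^2$ with $\Lambda\equiv\lambda$.

For noncompact $G$, the *Cheeger constant* is
$$h=\inf\{\mathcal A(\partial\Omega)/\operatorname{vol}\Omega:\ \Omega\subset G\text{ a smooth compact domain}\}.$$
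Changing the auxiliary inner product multiplies $\mathcal A$ and $\operatorname{vol}$ by the same constant, so it changes neither $\Lambda$ nor $h$. In the *Riemannian case* $F=|\cdot|$, the functional $\mathcal A$ is area and $\Lambda=2H$.

### Previous results

In the Riemannian case, Meeks, Mira, Pérez and Ros [MMPR1, MMPR2] proved that $H$-spheres are unique up to isometry and have index one. They exist for all $H$ in $\mathrm{SU}(2)$, and exactly for $2|H|>h$ in the other groups. This followed work of Hopf, Abresch–Rosenberg [AR], Daniel–Mira [DM] and Meeks [Me]. The only simply connected homogeneous three-manifolds that are not Lie groups are the products $S^2\times\mathbb R$, which are covered by [AR].

For general $F$, the classification is known for $G=\mathbb R^3$, where the spheres are Wulff shapes (He–Li [HL], Koiso–Palmer [KP]). Gálvez and Mira [GM] proved a general uniqueness theorem that assumes a suitable family of solutions is already known to exist. I know of no classification for general $F$ in any nonabelian group.

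It is conjectured that Riemannian $H$-spheres are embedded whenever $G$ is noncompact; see [MMP]. This is known when the isometry group has dimension at least four. By [DM, MMP, MMPR2] it is also known for $\mathrm{Sol}_3$ and for the nonunimodular groups with Milnor invariant $D\le1$. These results leave open the metrics with three-dimensional isometry group on $\widetilde{\mathrm E}(2)$, on the nonunimodular groups with $D>1$, and on $\widetilde{\mathrm{SL}}(2,\mathbb R)$.

### New results

**Theorem A.** *Let $G$ and $F$ be as above.*

1. *If $G=\mathrm{SU}(2)$, a $\lambda$-sphere exists for every $\lambda\in\mathbb R$. Otherwise a $\lambda$-sphere exists if and only if $|\lambda|>h$.*
2. *Any two $\lambda$-spheres differ by a left translation and a reparametrization.*
3. *Every $\lambda$-sphere has index one and nullity three, and its Gauss map is a diffeomorphism. Up to translation, the spheres depend smoothly on $\lambda$.*

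The Riemannian case is the theorem of [MMPR1, MMPR2] for Lie groups. We do not use that theorem.

To state the second result we need some notation. If $G$ is solvable, choose a two-dimensional abelian ideal $\mathfrak n$ and a vector $e\perp\mathfrak n$ with $F(e)=1$. Put
$$Z=\nabla F(e),\qquad A=\operatorname{ad}_Z|_{\mathfrak n}.\tag{1}$$
A nonzero vector of $\mathfrak{sl}(2,\mathbb R)$ is *elliptic*, *parabolic* or *hyperbolic* according as the Killing form is negative, zero or positive on it.

**Theorem B.** *A $\lambda$-sphere with $\lambda>0$ is embedded in each of the following cases.*

1. *$G$ is solvable and $A$ has real eigenvalues.*
2. *$G$ is solvable, $A$ has eigenvalues $\alpha\pm i\omega$ with $\omega>0$, and $\displaystyle\omega\int_{-1}^1\frac{ds}{\lambda+2\alpha s}\le\pi$.*
3. *$G=\widetilde{\mathrm{SL}}(2,\mathbb R)$, and whenever $\nabla F(\nu)$ is elliptic, every nonzero vector of $\nu^\perp$ is hyperbolic.*

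Cases 2 and 3 give new results already for ordinary mean curvature.

**Corollary C.** *Riemannian $H$-spheres are embedded in the following cases.*

1. *For **all** $H$, in $\widetilde{\mathrm{SL}}(2,\mathbb R)$ with an orthonormal left-invariant frame satisfying*
$$[E_2,E_3]=c_1E_1,\quad [E_3,E_1]=c_2E_2,\quad [E_1,E_2]=-c_3E_3,\qquad 0<c_1,c_2\le c_3 .$$
2. *For $|H|\ge1/\pi$, in $\widetilde{\mathrm E}(2)$ with any left-invariant metric, scaled so that $\det A=1$.*
3. *For $|H|\ge\coth(\pi/\sqrt{D-1})$, in a nonunimodular group with $D>1$ and any left-invariant metric, scaled so that $|\operatorname{tr}A|=2$. Here $D=\det A$, and spheres exist exactly for $|H|>1$.*

I do not prove the remaining cases of the embeddedness conjecture.

### Method

The continuity method for index-one spheres in §3 is that of [DM, MMPR1]. The idea of studying invariant limit surfaces comes from [MMPR1, MMPR2]. The main difficulty is to bound the area, which occupies most of [MMPR2]. We do this differently.

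For solvable groups we combine Gronwall's inequality with a Minkowski formula that comes from automorphisms. A formula of this kind in the Heisenberg group appears in [EM].

For the two simple groups we attach to each sphere an ovaloid in $\mathfrak g$. This construction generalizes Bonnet's parallel surface of constant Gauss curvature, and is an instance of the Lelieuvre representation of affine geometry. The convexity of the ovaloid controls all limit surfaces.

## 2. Basic identities

Let $\theta=f^{-1}df$, and use $\theta$ to identify $T_p\Sigma$ with $\nu(p)^\perp\subset\mathfrak g$. Put $X=\nabla F(\nu)$. This is the point with outer normal $\nu$ on the Wulff shape $W=\nabla F(S^2)$, a centrally symmetric ovaloid. We have
$$\langle\nu,X\rangle=F(\nu),\qquad |\langle\xi,Y\rangle|\le F(\xi)\quad(\xi\in\mathfrak g,\ Y\in W).$$
On $\nu^\perp$ define the endomorphisms
$$M=d\nu,\qquad a=D^2F(\nu)>0,\qquad B=dX=aM .$$

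Let $\chi(Y)=\operatorname{tr}\operatorname{ad}_Y$. The left-invariant field $Y$ has divergence $-\chi(Y)$. By the coarea formula and the first variation of $\int F(\nabla\zeta)$, the level sets of a submersion $\zeta$ have $\Lambda=\operatorname{div}X$. Here $X$ is regarded as a vector field by left translation. Since $dX$ takes values in $\nu^\perp$, this gives
$$\Lambda=\operatorname{tr}B-\chi(X).\tag{2}$$
In particular, $\Lambda=\lambda$ is a quasilinear elliptic equation.

Differentiate $\langle\nu,\theta\rangle=0$ and use $d\theta(v,w)=-[v,w]$. This gives
$$\langle Mv,w\rangle-\langle v,Mw\rangle=\langle\nu,[v,w]\rangle\qquad(v,w\in\nu^\perp).\tag{3}$$

For $K\in\mathfrak g$, the normal component of the right-invariant field generated by $K$ is
$$u_K=\langle\nu,\operatorname{Ad}_f^{-1}K\rangle=\langle\mu,K\rangle,\qquad \mu:=(\operatorname{Ad}_f^{-1})^T\nu\ne0 .$$
At a zero of $u_K$, the vector $w=\operatorname{Ad}_f^{-1}K$ is tangent. There (3) gives
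$$du_K(v)=\langle Mv,w\rangle-\langle\nu,[v,w]\rangle=\langle v,Mw\rangle.\tag{4}$$
Thus $u_K$ vanishes together with its gradient exactly where $\operatorname{Ad}_f^{-1}K\in\ker M$. Also,
$$\ker d(\mu/|\mu|)=(\operatorname{im}M)^\perp.\tag{5}$$

On a surface with constant $\Lambda$, the linearization of $-\Lambda$ is the self-adjoint Jacobi operator $L=\operatorname{div}(a\nabla\,\cdot)+q$, for some smooth function $q$. Index and nullity refer to $-L$. Left invariance gives $Lu_K=0$.

Call $\lambda_*\ge0$ a *foliation value* if there is a submersion $\zeta:G\to\mathbb R$ whose level sets are connected, noncompact, and have $\Lambda=\lambda_*$ when co-oriented by $\nabla\zeta$.

**Lemma 1.** *If $\lambda_*$ is a foliation value, then $\lambda_*\le h$, and there is no $\lambda$-sphere with $|\lambda|\le\lambda_*$.*

*Proof.* Let $X$ be the field of the foliation. The divergence theorem gives $\lambda_*\operatorname{vol}\Omega=\int_{\partial\Omega}\langle\nu,X\rangle\le\mathcal A(\partial\Omega)$.

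Let $f$ be a $\lambda$-sphere with $|\lambda|\le\lambda_*$. At a maximum of $\zeta\circ f$, co-orient $f$ by $\nabla\zeta$. It touches a leaf from the inner side and has $\Lambda=\pm\lambda\le\lambda_*$. By the strong maximum principle it lies in that leaf. But a sphere cannot be immersed in a connected noncompact surface. ∎

## 3. The family of index-one spheres

**Lemma 2.** *A $\lambda$-sphere of index one has nullity three and $\det M>0$, and its Gauss map is a diffeomorphism. Every other $\lambda$-sphere is a left translate of it.*

*Proof.* On any $\lambda$-sphere the map $K\mapsto u_K$ is injective, because $S^2$ has no nowhere vanishing tangent field. So the nullity is at least three.

Write $a=\varrho^2\tilde a$ with $\det\tilde a=1$. Then $Lu=\varrho(\tilde\Delta+\tilde q)(\varrho u)$, where $\tilde\Delta$ is the Laplacian of a metric with the same area form. We use Cheng's theorem [Ch], in its standard form for Schrödinger operators: on $S^2$, a second eigenfunction never vanishes together with its gradient, and the second eigenvalue has multiplicity at most three.

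If the index is one, then $0$ is the second eigenvalue. Hence the nullity is three, and $M$ is invertible by (4). So $\nu$ is a diffeomorphism. Its degree is $+1$ because $T\Sigma\cong\nu^*TS^2$ as oriented bundles. Therefore $\det M>0$.

For uniqueness we use the main theorem of [GM]. It concerns a class of co-oriented surfaces that is defined over each tangent plane by an elliptic equation. Suppose that the class contains a family whose tangent lifts are embedded and smoothly foliate the bundle of co-oriented tangent planes. Then every immersed sphere in the class belongs to that family.

Parametrize our sphere by its Gauss map. The lifts of its translates are the sets $\{(gf(\nu),\nu):\nu\in S^2\}$, $g\in G$. They smoothly foliate $G\times S^2$, so the theorem applies. ∎

In a continuous family of spheres of constant $\Lambda$, *having index one is an open and closed condition*, even when $F$ and the bracket vary. Indeed, let $\sigma_1<\sigma_2\le\cdots$ be the eigenvalues of $-L$. At least three of them vanish, so index one is the closed condition $\sigma_2=0$. By Lemma 2 it is equivalent to the open condition $\sigma_5>0$.

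**Lemma 3.** *Let $f_n$ be index-one $\lambda_n$-spheres with $\lambda_n\to\lambda\in\mathbb R$ and $f_n(p_n)=1$. Their second fundamental forms are uniformly bounded. A subsequence converges smoothly, in the pointed sense, to a complete connected surface $f:\Sigma\to G$ with $\Lambda=\lambda$.*

Pointed convergence means that each compact domain of $\Sigma$ is identified, for large $n$, with a domain of the $n$-th sphere, respecting base points, so that $f_n\to f$ smoothly on it.

*Proof.* Write $M=b+\tau J$, with $b$ symmetric and $J$ the rotation by $\pi/2$. By (3), $\tau$ is bounded. By (2), $\operatorname{tr}(ab)=\operatorname{tr}B$ is bounded. Also $\det b=\det M-\tau^2>-\tau^2$.

So the two real eigenvalues of $a^{1/2}ba^{1/2}$ have bounded sum, and their product is bounded below. Hence $b$ is bounded, and so is the second fundamental form. The surfaces are therefore graphs over tangent discs of uniform size. Schauder estimates and the usual diagonal argument finish the proof. ∎

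**Proposition 4.** *There is $\lambda_0\in[-\infty,\infty)$ with the following properties.*

* *For each $\lambda>\lambda_0$ there is an index-one $\lambda$-sphere $f_\lambda$, and up to translation it depends smoothly on $\lambda$.*
* *For large $\lambda$, $f_\lambda$ is embedded and co-oriented outward.*
* *If $\lambda_0$ is finite, then $\mathcal A(f_\lambda)\to\infty$ as $\lambda\downarrow\lambda_0$.*

*Proof.* We first show that an index-one sphere persists when the parameters change slightly. By the implicit function theorem there is a smooth family of normal graphs on which $\Lambda-\lambda$ lies in the kernel of the original $L$. This kernel is spanned by the original functions $u_K$. On the other hand, every immersed sphere satisfies
$$\int(\Lambda-\lambda)u_K\,dA=0\qquad(K\in\mathfrak g).$$
This holds because $\mathcal A$ is left invariant, right-invariant fields are divergence free, and $H_2(G)=0$. The $u_K$ of a nearby graph are close to the original ones, so these identities force $\Lambda=\lambda$.

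In the abelian group, $W$ has $B=I$ and $\Lambda=2$. It has index one, as we see by deforming $F$ linearly to the Euclidean norm.

Now give $\mathfrak g$ the bracket $\varepsilon[\cdot,\cdot]$. In exponential coordinates on a fixed large ball, the problem depends smoothly on $\varepsilon$ near $0$. So $W$ persists for small $\varepsilon>0$. The isomorphism $Y\mapsto\varepsilon Y$ turns it into an embedded index-one $(2/\varepsilon)$-sphere in $G$.

The set of $\lambda$ admitting an index-one sphere is therefore open and contains a neighbourhood of $+\infty$. Let $(\lambda_0,\infty)$ be the corresponding component. Smooth dependence follows from persistence and uniqueness.

Suppose $\lambda_0$ is finite and the areas stay bounded along a sequence $\lambda_n\downarrow\lambda_0$. Then the limit in Lemma 3 is compact, so it is an index-one $\lambda_0$-sphere. This contradicts the definition of $\lambda_0$. ∎

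For noncompact $G$, let $V(\lambda)$ be the algebraic volume enclosed by $f_\lambda$. Write $\mathcal A(\lambda)=\mathcal A(f_\lambda)$ and $E=\mathcal A-\lambda V$.

**Lemma 5.** *If $\lambda_0$ is finite, there is no constant $C>0$ such that $\mathcal A+|V|\le CE$ for all $\lambda$ near $\lambda_0$.*

*Proof.* The first variation formula gives $\mathcal A'=\lambda V'$, so $E'=-V$. The inequality would give $|E'|\le CE$. Then $E$, and hence $\mathcal A$, would stay bounded as $\lambda\downarrow\lambda_0$. ∎

## 4. Solvable groups

**Proposition 6.** *If $G$ is solvable, then $\lambda_0=|\operatorname{tr}A|$, and this is a foliation value.*

*Proof.* Use the notation (1). The cosets of $\exp\mathfrak n$ have constant $X=\pm Z$. By (2), $|\operatorname{tr}A|$ is a foliation value. Lemma 1 gives $\lambda_0\ge|\operatorname{tr}A|$.

Since $\langle e,Z\rangle=1$, the map $\delta Y=Y-\langle e,Y\rangle Z$ is the projection onto $\mathfrak n$ along $Z$. It is a derivation, because $\mathfrak n$ is an abelian ideal of codimension one.

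The automorphism of $G$ with differential $\exp(t\delta)$ multiplies volume by $\exp(2t)$. It replaces $\nu\,dA$ by $\exp(2t-t\delta^T)\nu\,dA$. Since $f_\lambda$ is critical for $\mathcal A-\lambda V$, differentiation at $t=0$ gives
$$2\mathcal A-\int\langle\nu,\delta X\rangle\,dA=2\lambda V .$$
That is,
$$E=\frac12\int\Gamma(\nu)\,dA,\qquad \Gamma(\nu)=F(\nu)-\langle e,X\rangle\langle\nu,Z\rangle .\tag{6}$$
We have $|\langle e,X\rangle|\le F(e)=1$ and $|\langle\nu,Z\rangle|\le F(\nu)$. The second inequality is strict unless $\nu\parallel e$. So $\Gamma\ge0$, and $\Gamma$ vanishes only when $\nu\parallel e$.

Suppose $\lambda_0>|\operatorname{tr}A|$, and consider $\lambda\in(\lambda_0,\lambda_0+1]$. The integral of $\Gamma$ over every intrinsic unit disc of $f_\lambda$ is at least a fixed $c>0$. Otherwise Lemma 3 would give a limit with $\Lambda\ge\lambda_0$ and with $\nu\parallel e$ on a disc, contradicting (2).

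Take a maximal family of disjoint unit discs. The concentric discs of radius two cover the sphere and have uniformly bounded area. So (6) gives $\mathcal A\le CE$. Since $\lambda V=\mathcal A-E$ and $\lambda_0>0$, we also get $|V|\le C'E$. This contradicts Lemma 5. ∎

## 5. Simple groups

In this section $G$ is $\mathrm{SU}(2)$ or $\widetilde{\mathrm{SL}}(2,\mathbb R)$. Then $\chi=0$, so $\operatorname{tr}B=\lambda$. Hence $\lambda I-B$ is the adjugate $\operatorname{adj}B$.

### The ovaloid

**Lemma 7.** *On an index-one $\lambda$-sphere there is a map $\psi:S^2\to\mathfrak g$ with*
$$d\psi=\operatorname{Ad}_f(\lambda\theta-dX)=\operatorname{Ad}_f\circ\operatorname{adj}B .\tag{7}$$
*It is an embedding onto the boundary of a strictly convex body, with outer normal $\mu$, and*
$$\langle d\mu(v),d\psi(v)\rangle=\det M\,\langle v,(\operatorname{adj}a)v\rangle .\tag{8}$$

*Proof.* Put $\beta=\lambda\theta-dX$. Then
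$$\operatorname{Ad}_f^{-1}d(\operatorname{Ad}_f\beta)(v,w)=d\beta(v,w)+[v,\beta w]+[\beta v,w]=\big(-\lambda+\operatorname{tr}(\lambda I-B)\big)[v,w]=0 .$$
So $\psi$ exists. It is an immersion because $\det B>0$. Its tangent plane is $\operatorname{Ad}_f(\nu^\perp)=\mu^\perp$.

Apply (4) with $w=(\operatorname{adj}B)v=(\operatorname{adj}M)(\operatorname{adj}a)v$ to obtain (8). Thus the second fundamental form of $\psi$ is definite, and Hadamard's theorem on ovaloids applies. ∎

### Limit surfaces

Until Proposition 10, assume that $\lambda_0$ is finite. If $G=\widetilde{\mathrm{SL}}(2,\mathbb R)$, assume also that $\lambda_0>0$.

Let $\mathcal M$ be the set of pointed limits of translates of $f_{\lambda_n}$, with $\lambda_n\to\lambda_0$, on which $\det M\equiv0$.

This set is nonempty. Indeed, on each sphere $\det M>0$ and $\int\det M\,dA=4\pi$, while the intrinsic diameters tend to infinity. So there are discs with radii tending to infinity on which the integral of $\det M$ tends to zero. Take their centres as base points.

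By a diagonal argument, if $f\in\mathcal M$ and $q_i\in\Sigma$, then a subsequence of $(f(q_i)^{-1}f,q_i)$ converges to an element of $\mathcal M$.

On every element of $\mathcal M$, the rank of $M$ is exactly one and $|M|$ is bounded away from zero. For $\widetilde{\mathrm{SL}}(2,\mathbb R)$ this follows from $\operatorname{tr}B=\lambda_0>0$. For $\mathrm{SU}(2)$ it follows from (3), since no plane is a subalgebra.

**Lemma 8.** *Let $f:\Sigma\to G$ belong to $\mathcal M$.*

(a) *There is $K\ne0$ with $u_K\equiv0$, and $\operatorname{Ad}_f^{-1}K$ spans $\ker M$ everywhere. There is a function $\varphi:\Sigma\to\mathbb R$ with $\operatorname{Ad}_f\circ\operatorname{adj}B=K\,d\varphi$.*

(b) *Let $\vartheta$ be the polar angle of $\mu$ in the plane $K^\perp$. Then $(\vartheta,\varphi):\Sigma\to S^1\times\mathbb R$ is an injective local diffeomorphism.*

(c) *If $\varphi$ is onto $\mathbb R$, then no level set of $\varphi$ has a compact component.*

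*Proof.* (a) By (5), $\mu/|\mu|$ has constant rank one, so locally its image is a regular spherical curve. Suppose this curve has nonzero geodesic curvature at some point. Take $K$ normal to the tangent great circle there. Then, locally, $u_K$ has one sign and vanishes exactly along a curve. This contradicts the strong maximum principle for $Lu_K=0$.

So the curve lies in a great circle, and some $u_K$ with $K\neq0$ vanishes on an open set. By unique continuation $u_K\equiv0$. By (4), $\operatorname{Ad}_f^{-1}K$ spans $\ker M$.

Let $\psi_n$ be the ovaloids of the approximating spheres, normalized to vanish at the base points. By (7) they converge smoothly on compact sets to a map $\psi:\Sigma\to\mathfrak g$ satisfying (7). The image of $\operatorname{adj}B$ is $\ker B=\ker M$. Hence $\psi=\varphi K$ for a function $\varphi$.

(b) By (5), $\ker d\vartheta=(\operatorname{im}M)^\perp$. Also $\ker d\varphi=\operatorname{im}B=a(\operatorname{im}M)$. These lines are distinct because $a>0$. So $(\vartheta,\varphi)$ is a local diffeomorphism.

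Normalize $|K|=1$. Let $\varphi_n=\langle\psi_n,K\rangle$, and let $\vartheta_n$ be the polar angle of the projection of $\mu_n$ to $K^\perp$. Plane sections of an ovaloid are strictly convex curves. So $(\vartheta_n,\varphi_n)$ is injective away from the top and bottom points. A local diffeomorphism that is a smooth limit of injective maps is injective.

(c) Suppose that $\varphi$ is onto and that a level set has a compact component. After adding constants, we may assume the level is $0$. The range of $\varphi_n$ contains an interval $(-T_n,T_n)$ with $T_n\to\infty$.

Let $k(\vartheta,y)$ be the support function of the section of the $n$-th ovaloid at height $y$. Put $\mathbf n=(\cos\vartheta,\sin\vartheta)\in K^\perp$. In the coordinates $(\vartheta,y)=(\vartheta_n,\varphi_n)$ we have
$$\psi_n=k\mathbf n+k_\vartheta\mathbf n'+yK,$$
and $\mu_n$ is a positive multiple of $\mathbf n-k_yK$. So $\langle d\mu_n,d\psi_n\rangle$ is a positive multiple of
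$$(k+k_{\vartheta\vartheta})\,d\vartheta^2-k_{yy}\,dy^2 .$$
In particular, the perimeter
$$\ell(y)=\int_0^{2\pi}k\,d\vartheta=\int_0^{2\pi}(k+k_{\vartheta\vartheta})\,d\vartheta$$
is positive and concave. Comparison with (8) gives
$$\frac{k+k_{\vartheta\vartheta}}{-k_{yy}}=\frac{\langle\partial_\vartheta,(\operatorname{adj}a)\partial_\vartheta\rangle}{\langle\partial_y,(\operatorname{adj}a)\partial_y\rangle}.\tag{9}$$

The compact component has a compact annular neighbourhood $U$ foliated by closed level curves of $\varphi$. So there is $\eta>0$ such that, for $|y|\le\eta$ and large $n$, the set $U$ contains a closed curve on which $\varphi_n=y$. Sections of an ovaloid are connected, so this curve is the whole section.

On $U$ the maps $(\vartheta_n,\varphi_n)$ converge to a local diffeomorphism. Hence (9) is bounded on these sections by a constant $C$ independent of $n$. Integrating in $\vartheta$ gives $\ell\le-C\ell''$ on $[-\eta,\eta]$. Since $\ell$ is concave and positive on $(-T_n,T_n)$,
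$$\eta\big(\ell(-\eta)+\ell(\eta)\big)\le\int_{-\eta}^{\eta}\ell\le C\big(\ell'(-\eta)-\ell'(\eta)\big)\le C\,\frac{\ell(-\eta)+\ell(\eta)}{T_n-\eta}.$$
This is false for large $n$. ∎

**Lemma 9.** *On every element of $\mathcal M$, $\operatorname{Ad}_f$ is unbounded.*

*Proof.* Suppose it is bounded. The differential of $(\vartheta,\varphi)$ is a continuous function of the data $(\operatorname{Ad}_f,\nu,M)$, and these data have compact closure. On that closure, $M$ still has rank one with kernel spanned by $\operatorname{Ad}_f^{-1}K$. So the computation in Lemma 8(b) shows that the differential is invertible there.

Its inverse is therefore uniformly bounded on $\Sigma$. Since $\Sigma$ is complete, $(\vartheta,\varphi)$ is a covering of $S^1\times\mathbb R$. It is injective, so it is a diffeomorphism. This contradicts Lemma 8(c). ∎

We use the following standard facts about $\widetilde{\mathrm{SL}}(2,\mathbb R)$.

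* Its one-parameter subgroups are closed lines.
* A nonzero vector lies in a two-dimensional subalgebra $\mathfrak p$ if and only if it is not elliptic.
* Each such $\mathfrak p$ has a parabolic line as its derived algebra, and its subgroup $P$ is diffeomorphic to a plane.
* For elliptic $Y$, the map $P\times\mathbb R\to G$, $(x,t)\mapsto x\exp(tY)$, is a diffeomorphism. This is the Iwasawa decomposition.

**Proposition 10.** *If $G=\mathrm{SU}(2)$, then $\lambda_0=-\infty$. If $G=\widetilde{\mathrm{SL}}(2,\mathbb R)$, then $\lambda_0$ is a foliation value.*

*Proof.* The first statement follows from Lemma 9, since $\mathrm{SU}(2)$ is compact.

Let $G=\widetilde{\mathrm{SL}}(2,\mathbb R)$. The cosets of a two-dimensional subgroup have constant $\nu$, so $0$ is a foliation value by (2). Hence $\lambda_0\ge0$, and we may assume $\lambda_0>0$. Take $f\in\mathcal M$, with $K$ as in Lemma 8.

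*Step 1: we may assume that $K$ is not elliptic.* Suppose it is. The adjoint group acts properly on elliptic vectors. So Lemma 9 gives points $q_i$ with $|\operatorname{Ad}_{f(q_i)}^{-1}K|\to\infty$. The Killing form is constant on these vectors, so their directions subconverge to a parabolic vector $K_\infty$. A limit of $(f(q_i)^{-1}f,q_i)$ has $u_{K_\infty}\equiv0$. Replace $f$ by this limit.

Choose a two-dimensional subalgebra $\mathfrak p\ni K$. Let $z:G\to P\backslash G=\mathbb R$ be the quotient map, normalized so that $|\nabla z|=1$.

Since $u_K\equiv0$, left translation by $\exp(tK)$ lifts to a free proper isometric flow $\Phi_t$ on $\Sigma$. The quotient $Q$ is a complete connected one-manifold. The flow preserves $z\circ f$ and $d\varphi$. Hence
$$\varphi\circ\Phi_t=\varphi+\kappa t$$
for a constant $\kappa$.

*Step 2: $Q$ is a line.* Suppose it is a circle. If $\kappa=0$, then $\varphi$ descends to a function on a circle without critical points, which is impossible. If $\kappa\neq0$, then $\varphi$ is onto and its level sets are diffeomorphic to $Q$. This contradicts Lemma 8(c).

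*Step 3: $z\circ f$ has at most two critical orbits.* At a critical point $\mu\perp\mathfrak p$, so $\vartheta$ takes one of two values. It is therefore constant along a critical orbit. If such an orbit exists, injectivity of $(\vartheta,\varphi)$ forces $\kappa\ne0$. The orbit then covers a whole line $\{\vartheta\}\times\mathbb R$. By injectivity again, each of the two values accounts for at most one orbit.

*Step 4: $|\nabla(z\circ f)|\ge c>0$ outside a compact subset of $Q$.* Otherwise take points $q_i$, diverging in $Q$, at which this gradient tends to zero. Choose an orthonormal basis $K_i,K_i'$ of $\mathfrak p_i=\operatorname{Ad}_{f(q_i)}^{-1}\mathfrak p$ with $K_i$ parallel to $\operatorname{Ad}_{f(q_i)}^{-1}K$. Then
$$|\langle\nu(q_i),K_i'\rangle|=|\nabla(z\circ f)|(q_i)\to0 .$$
Pass to a limit of $(f(q_i)^{-1}f,q_i)$ and of the bases. On the limit, $u_{K_\infty}\equiv0$, and $u_{K'_\infty}$ vanishes at the base point. There $\ker M=\mathbb RK_\infty$, so $du_{K'_\infty}\neq0$ by (4).

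This zero therefore persists. So $z\circ f$ has critical points near $q_i$ for all large $i$, contradicting Step 3.

*Step 5: the foliation.* Take any sequence $q_i$ diverging in $Q$. Replace $f$, $\mathfrak p$ and $K$ by limits of $f(q_i)^{-1}f$, $\mathfrak p_i$ and $K_i$. By Step 4, we now have $|\nabla(z\circ f)|\ge c$ everywhere.

Hence $z\circ f$ induces a diffeomorphism $Q\to\mathbb R$. So the surface has a parametrization $(t,y)\mapsto\exp(tK)g(y)$, $(t,y)\in\mathbb R^2$, with $z(g(y))=y$.

Complete $K$ to a basis $K,K'$ of $\mathfrak p$ in which one of the two vectors spans $[\mathfrak p,\mathfrak p]$. Then $(r,t)\mapsto\exp(rK')\exp(tK)$ is a diffeomorphism onto $P$. Therefore
$$(r,t,y)\mapsto\exp(rK')\exp(tK)g(y)$$
is a diffeomorphism $\mathbb R^3\to G$. The level sets of $r$ are left translates of the surface. Taking $\zeta=r$ or $\zeta=-r$ shows that $\lambda_0$ is a foliation value. ∎

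## 6. Proof of Theorem A

For $\mathrm{SU}(2)$, Proposition 10 gives an index-one sphere for every $\lambda$.

Let $G$ be noncompact. By Propositions 6 and 10, $\lambda_0$ is a foliation value. Lemma 1 gives $0\le\lambda_0\le h$, and shows that no $\lambda$-sphere has $|\lambda|\le\lambda_0$. For $|\lambda|>\lambda_0$ there is an index-one sphere, after reversing the co-orientation if $\lambda<0$. It remains to show that $\lambda_0\ge h$.

Let $N:G\to\mathbb Z$ be the winding number function of $f_\lambda$. It has compact support and bounded variation, $V=\int N$, and $\int F(DN)\le\mathcal A$. The definition of $h$ and the coarea formula give $h\int|u|\le\int F(Du)$ for smooth compactly supported $u$. By approximation the same holds for $N$. Thus
$$h|V|\le\mathcal A .$$
If $\lambda_0<h$, then for $\lambda$ near $\lambda_0$ we would have $E\ge(1-\lambda/h)\mathcal A$ and $|V|\le\mathcal A/h$. This contradicts Lemma 5. Hence $\lambda_0=h$, which proves part 1.

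In all cases, whenever a $\lambda$-sphere exists, one of index one exists. Parts 2 and 3 now follow from Lemma 2 and Proposition 4. ∎

## 7. Embeddedness

We now prove Theorem B. Its hypotheses persist when $\lambda$ increases. Embeddedness is an open condition, and it holds for large $\lambda$. So if the theorem fails, we may take the largest $\lambda$ for which $f=f_\lambda$ is not embedded. Then $f$ is a smooth limit of embedded, outward co-oriented spheres $f_n$.

### The first self-contact

After a translation, $f(p)=f(q)=1$ with $p\ne q$. The two sheets are tangent, since a transverse intersection would persist. Because $\nu$ is injective,
$$\nu(q)=-\nu(p),\qquad X(q)=-X(p),$$
and no third sheet passes through $1$.

In a small box about $1$, each $f_n$ consists of two disjoint graphs. Suppose the gap between them were inside the sphere for infinitely many $n$. Comparing the two limit sheets at $1$, with a common co-orientation, would give $-\lambda\ge\lambda$. So, for large $n$, *the gap is outside the sphere and the other two regions of the box are inside*.

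### Slices

Let $\mathfrak p\ne\nu(p)^\perp$ be a two-dimensional subalgebra, with subgroup $P$. The map $S^2\to G/P\cong\mathbb R$ induced by $f$ is critical exactly where $\nu\perp\mathfrak p$. It therefore has just two critical points, its maximum and its minimum. Hence $\gamma=f^{-1}(P)$ is a regular simple closed curve in $S^2$ through $p$ and $q$.

Orient $\mathfrak p$. Along $\gamma$, write the projection of $\nu$ to $\mathfrak p$ as $\varrho\,\mathbf n(\vartheta)$, where $\varrho>0$ and $\mathbf n(\vartheta)=(\cos\vartheta,\sin\vartheta)$. Parametrize $\gamma$ so that its velocity is $v=\mathbf n(\vartheta+\pi/2)$.

**Lemma 11.** *Along one of the two arcs of $\gamma$ between $p$ and $q$, the total change of $\vartheta$ is $-\pi$.*

*Proof.* The corresponding slice of $f_n$ is a counterclockwise Jordan curve in the plane $P$. Join its two strands near $1$ by a short segment across the gap, perpendicular to their common limiting tangent. This segment lies outside the Jordan curve. So, together with one of the two arcs, it bounds a disc outside the curve.

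That arc runs clockwise around the disc, and each of the two corners contributes a turning that tends to $-\pi/2$. By the theorem of turning tangents, the turning of the arc tends to $-\pi$.

The limit arc is a loop with opposite end tangents. Its turning is therefore the same in every positively oriented global frame of $P$, including the left-invariant one. ∎

Choose $e\perp\mathfrak p$ with $F(e)=1$, and put $s=\langle e,X\rangle\in(-1,1)$. By strict convexity, $(\vartheta,s)$ are coordinates on $W$ minus two points.

**Lemma 12.** *Along $\gamma$,*
$$(\lambda+\chi(X))\,\vartheta'+g(\vartheta,s)\,s'>0,\tag{10}$$
*where $g$ is a smooth function on $S^1\times(-1,1)$. If $G$ is solvable and $\mathfrak p=\mathfrak n$, then $g=-\langle\mathbf n(\vartheta),Av\rangle$.*

*Proof.* On $\nu^\perp$ use the inner product $(x,y)=\langle a^{-1}x,y\rangle$, so that $(Bx,y)=\langle Mx,y\rangle$. Let $w\in\nu^\perp$ satisfy $(v,w)=0$ and $\langle e,w\rangle=1$. Write
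$$Bv=b_{11}v+b_{21}w,\qquad Bw=b_{12}v+b_{22}w .$$
Then $s'=b_{21}$ and $\varrho\vartheta'=\langle Mv,v\rangle=b_{11}(v,v)$. By (3),
$$\langle\nu,[v,w]\rangle=b_{21}(w,w)-b_{12}(v,v).$$
Consequently
$$(\operatorname{tr}B)\,\varrho\vartheta'+\langle\nu,[v,w]\rangle s'=(Bv,Bv)+(v,v)\det B>0 .$$
By (2), this is (10) with $g=\langle\nu,[v,w]\rangle/\varrho$, which depends only on $\nu$.

If $\mathfrak p=\mathfrak n$, then $w\in Z+\mathfrak n$, so $[v,w]=-Av$. ∎

### Proof of Theorem B, cases 1 and 2

Take $\mathfrak p=\mathfrak n$. We have $\mathfrak n\neq\nu(p)^\perp$. Otherwise $p$ and $q$ would be the maximum and the minimum of the nonconstant map to $G/P$, although they have the same image.

Here $\chi(X)=s\operatorname{tr}A$. Since $\lambda>|\operatorname{tr}A|$, the coefficient of $\vartheta'$ in (10) is positive.

Suppose $A$ has a real eigenvector. Then $g$ vanishes for $\vartheta\in\vartheta_0+\pi\mathbb Z$, for some $\vartheta_0$. By (10), $\vartheta'>0$ at all these values. So $\vartheta$ cannot decrease by $\pi$ along any arc. This contradicts Lemma 11.

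Suppose the eigenvalues are $\alpha\pm i\omega$. Choose the auxiliary inner product and the orientation of $\mathfrak n$ so that $A=\alpha I+\omega J$. This does not affect $Z$ or $s$, which depend only on the covector $\langle e,\cdot\rangle$. Then $g=\omega$, and (10) says that
$$\vartheta+\omega\int_0^s\frac{d\sigma}{\lambda+2\alpha\sigma}$$
increases strictly along $\gamma$. By hypothesis, the second term changes by at most $\pi$. This again contradicts Lemma 11.

### Proof of Theorem B, case 3

We first show that $X(p)$ is elliptic. Otherwise it lies in a two-dimensional subalgebra $\mathfrak p$. We have $\mathfrak p\neq\nu(p)^\perp$ because $\langle\nu,X\rangle>0$. For this slice, $s(p)=s(q)=0$.

Since $g$ is periodic in $\vartheta$, every solution of $d\vartheta/ds=-g/\lambda$ exists on all of $(-1,1)$. For $(\vartheta,s)\in\mathbb R\times(-1,1)$, let $c(\vartheta,s)$ be the value at $s=0$ of the solution through that point. Then $dc$ is a positive multiple of $\lambda\,d\vartheta+g\,ds$. By (10), $c$ increases along $\gamma$.

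But $c=\vartheta$ at $p$ and at $q$. So the total change of $\vartheta$ is positive on both arcs, contradicting Lemma 11.

Thus $X(p)$ is elliptic. By hypothesis, the Killing form is positive definite on $\nu(p)^\perp$. Let $Y$ span the Killing-orthogonal complement of this plane. Then $Y$ is elliptic.

Fix a two-dimensional subgroup $P$, and put
$$P_\beta=\exp(\beta Y)\,P\exp(-\beta Y).$$
Here $\beta$ runs over the circle given by one period of $\operatorname{Ad}_{\exp(\beta Y)}$, and we orient $P_\beta$ by conjugation. Each $P_\beta$ is transverse to $\nu(p)^\perp$, because its Lie algebra contains a parabolic vector.

The slices $\gamma_\beta=f^{-1}(P_\beta)$ form a smooth circle of oriented simple closed curves through $p$ and $q$. Their directions at $p$ make one full turn, because $\operatorname{Ad}_{\exp(\beta Y)}$ rotates $\nu(p)^\perp$ once.

Parametrize the arc of $\gamma_\beta$ from $p$ to $q$ by $[0,1]$ at constant speed. This defines a continuous map from the suspension of the circle to $S^2$. The point $p$ has exactly one preimage, and the local degree there is $\pm1$. So the map is onto, and
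$$f(S^2)\subset\bigcup_\beta P_\beta .$$

By the Iwasawa decomposition, the proper ray $\{\exp(tY):t>0\}$ meets no $P_\beta$. So it misses $f(S^2)$, and $f$ has winding number zero about each of its points.

However, $Y$ is transverse to the two sheets. For small fixed $t>0$, the point $\exp(tY)$ therefore lies inside $f_n$ for all large $n$. So the winding number there is one. This contradiction proves Theorem B. ∎

### Proof of Corollary C

In part 1, the Killing form is a positive multiple of $x_1^2/c_1+x_2^2/c_2-x_3^2/c_3$, and $\nabla F(\nu)=\nu$. If $\nu$ is elliptic, then $c_1,c_2\le c_3$ gives $\nu_1^2+\nu_2^2<\nu_3^2$. So every nonzero $y\perp\nu$ satisfies
$$y_3^2<y_1^2+y_2^2\le c_3\,(y_1^2/c_1+y_2^2/c_2),$$
and is hyperbolic. Case 3 of Theorem B applies.

For parts 2 and 3, apply case 2 of Theorem B with $\lambda=2|H|$. In part 2 we have $\alpha=0$ and $\omega=1$, and the condition is $1/|H|\le\pi$. In part 3 we have $|\alpha|=1$ and $\omega=\sqrt{D-1}$, and the condition is $\omega\operatorname{arcoth}|H|\le\pi$. ∎
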